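# Optimal sets in quantitative Faber–Krahn and isoperimetric inequalities via discontinuous Bernoulli weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the best constants in the sharp quantitative Faber–Krahn, Saint-Venant and isoperimetric inequalities, written with the Fraenkel asymmetry, are attained. We prove that they are for the torsional rigidity and for the perimeter in every dimension $N\ge2$, and for the first Dirichlet eigenvalue in the plane. For the torsion and the eigenvalue, an optimal set solves a one-phase problem whose weight jumps across a sphere. We linearize this problem at the ball with no regularity assumption, and we use the jump to show that optimal sets are never strictly convex.

**AMS Subject Classification:** 35R35, 49Q10, 35P15.

## 1. Introduction

This paper concerns the extremal sets of three stability inequalities. Let $N\ge2$, let $B\subset\mathbb R^N$ be the unit ball and $\omega=|B|$. For $q\in\{1,2\}$ and an open set $\Omega$ of finite measure, put
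$$\ell_q(\Omega)=\min_{u\in H^1_0(\Omega)\setminus\{0\}}\frac{\|\nabla u\|_2^2}{\|u\|_q^2},\qquad \delta_q(\Omega)=\frac{|\Omega|^\gamma\ell_q(\Omega)}{\omega^\gamma\ell_q(B)}-1,\qquad \gamma=\frac2q+\frac2N-1 .$$
Thus $\ell_2$ is the first Dirichlet eigenvalue and $\ell_1$ is the inverse of the torsional rigidity. The Fraenkel asymmetry is
$$\mathcal A(\Omega)=\min\big\{|\Omega\triangle B'|/|\Omega|\ :\ B'\text{ a ball},\ |B'|=|\Omega|\big\},$$
and a ball realizing the minimum is called a Fraenkel ball. Brasco, De Philippis and Velichkov [5] proved that
$$c_q:=\inf\big\{\delta_q(\Omega)/\mathcal A(\Omega)^2\ :\ \mathcal A(\Omega)>0\big\}>0 .$$
We call $\Omega$ *optimal* if it attains this infimum. Our main results are the following.

**Theorem 1.1 (Existence of optimal sets).**

1. For every $N\ge2$, the constant $c_1$ is attained by a bounded open set.
2. For $N=2$, the constant $c_2$ is attained by an open set.

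**Theorem 1.2 (Effect of the jump).** Let $N\ge2$, $q\in\{1,2\}$ and $\tau>0$. No minimizer of $\delta_q-\tau\mathcal A$ among open sets of finite measure is strictly convex. In particular, no optimal set is strictly convex.

The estimate behind Theorem 1.1 also applies to the perimeter. Let
$$\delta_P(E)=\frac{P(E)}{N\omega^{1/N}|E|^{1-1/N}}-1,\qquad c_P:=\inf\big\{\delta_P(E)/\mathcal A(E)^2\ :\ \mathcal A(E)>0\big\}.$$
Fusco, Maggi and Pratelli [11] proved that $c_P>0$.

**Theorem 1.3 (The isoperimetric inequality).** For every $N\ge2$, the constant $c_P$ is attained by a bounded set of finite perimeter.

**Remark 1.4 (Earlier work).** For $N=2$, Theorem 1.3 is due to Cicalese and Leonardi [8], with a second proof by Bianchini, Croce and Henrot [3]. The problem for planar convex sets was solved in [2]. To our knowledge, attainment of $c_P$ was open for every $N\ge3$, and attainment of $c_1$ and $c_2$ was open in every dimension. The inequality of [5] has been strengthened in [1], and a computable constant was recently obtained in [12]; see [4] for a survey.

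As in [3, 8], and as in König's work [15] on the Sobolev inequality, the main task is to show that minimizing sequences stay away from the set of extremals.

**Remark 1.5 (What is not proved).** We do not decide whether $c_2$ is attained for $N\ge3$. Proposition 5.1 reduces attainment to a strict inequality, which we verify only for $N=2$. We also do not identify the optimal sets or the values of the constants.

### 1.1. The asymmetry as a discontinuous weight

An optimal set $\Omega$ minimizes $\delta_q-\tau\mathcal A$ with $\tau=2c_q\mathcal A(\Omega)$. Indeed, every $\Omega'$ satisfies
$$\delta_q(\Omega')\ge c_q\mathcal A(\Omega')^2\ge\tau\mathcal A(\Omega')-c_q\mathcal A(\Omega)^2,$$
with equality for $\Omega'=\Omega$. Among sets of measure $\omega$, minimizing $\delta_q-\tau\mathcal A$ means minimizing
$$\ell_q(\Omega)+\max_{x\in\mathbb R^N}\int_\Omega \frac{2\tau\,\ell_q(B)}{\omega}\,1_{B_1(x)} .\tag{1.1}$$
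This is a one-phase Bernoulli problem whose weight jumps across a sphere.

Ferreri and Velichkov [9] studied such weights and noted their relation to the Fraenkel asymmetry. They showed that a minimizing free boundary cannot cross the jump transversally, because a half-space blow-up has only one slope. Their regularity theorems do not apply directly to (1.1), since the sphere moves with the competitor, but this phenomenon suggests Theorem 1.2. Instead of reducing (1.1) to smooth nearly spherical sets, as is done for the perimeter in [7], we linearize through an integral identity.

### Outline of the proofs and plan of the paper

For a function $h$ on $\partial B$, let $h_k$ be its component in the spherical harmonics of degree $k$. All norms on $\partial B$ refer to the normalized measure. Given positive numbers $\mu=(\mu_k)_{k\ge2}$, define
$$S(\mu)=\sup\Big\{\sum_{k\ge2}\frac{\|s_k\|_2^2}{\mu_k}\ :\ s:\partial B\to\{-1,1\}\text{ measurable}\Big\}.\tag{1.2}$$
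The function $s$ is the linearized discontinuous weight: it records on which side of the sphere the free boundary lies. Let $\nu=N/2-1$, let $j$ be the first positive zero of $J_\nu$, and put
$$\mu^{(1)}_k=k-1,\qquad \mu_k^{(2)}=\frac{jJ_{\nu+k-1}(j)}{J_{\nu+k}(j)}-k+1,\qquad \mu^P_k=(k-1)(k+N-1).$$

**Theorem 1.6 (Linearization).** Let $N\ge2$ and $q\in\{1,2\}$. If $\Omega_n$ are open sets with $0<\mathcal A(\Omega_n)\to0$, then
$$\liminf_{n\to\infty}\frac{\delta_q(\Omega_n)}{\mathcal A(\Omega_n)^2}\ge\frac{\gamma}{N\,S(\mu^{(q)})}.$$

A two-valued function cannot put much of its mass in degrees $2$ and $3$. We quantify this well enough to show that two or three distant balls have a smaller ratio than the bound in Theorem 1.6. Existence then follows by compactness.

The paper is organized as follows.

- Section 2 contains two modifications of sets.
- In Section 3 we prove Theorem 1.6.
- In Section 4 we estimate $S(\mu)$.
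- Sections 5 and 6 contain the proofs of Theorems 1.1 and 1.2.
- In Section 7 we treat the perimeter.

## 2. Preliminaries

We write $L=\ell_q(B)$, $R(u)=\|\nabla u\|_2^2/\|u\|_q^2$ and $\Omega_u=\{u>0\}$. We also set $\Theta(E)=\sup_x|E\cap B_1(x)|$, so that $\mathcal A(E)=2-2\Theta(E)/\omega$ when $|E|=\omega$. Directly from the definition,
$$|\mathcal A(E)-\mathcal A(F)|\le C\frac{|E\triangle F|}{|E|}\quad\text{if }|E\triangle F|\le\frac{|E|}2,\tag{2.1}$$
$$\mathcal A(F)\ge\frac{\mathcal A(E)-2t}{1-t}\quad\text{if }F\subset E\text{ and }|F|=(1-t)|E|.\tag{2.2}$$

For a measurable set $E$ of finite measure, let $H(E)$ be the space of functions in $H^1(\mathbb R^N)$ that vanish a.e. outside $E$. It embeds compactly in $L^q$. Every $u\in H(E)$ belongs to $H^1_0(\Omega)$ for open sets $\Omega\supset E$ with $|\Omega\setminus E|$ arbitrarily small. Hence
$$\frac{R(u)\,|E|^\gamma}{L\,\omega^\gamma}-1\ge c_q\,\mathcal A(E)^2\qquad\text{for every }u\in H(E)\setminus\{0\}.\tag{2.3}$$

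Suppose that $u\ge0$, $\|u\|_q=1$, and that $u$ minimizes $R$ in $H(E)$ or in $H^1_0(\Omega)$. The competitors $(u-t\zeta)_+$ with $\zeta\ge0$ give
$$-\Delta u\le R(u)\,u^{q-1}\quad\text{in }\mathcal D'(\mathbb R^N),\tag{2.4}$$
where $u^0=1$. In particular, $u$ is bounded.

**Lemma 2.1.** If $0<|E|\le\omega$, there is a finite union $D$ of open balls such that $|E\cup D|=\omega$ and $\Theta(E\cup D)=\Theta(E)$.

*Proof.* Let $\Theta=\Theta(E)$, and define $\rho_0<1$ by $|B_{\rho_0}|=\Theta/2$. Choose at least $4\omega/\Theta$ points $x_i$, at mutual distance greater than $4$, with $|E\cap B_3(x_i)|\le\Theta/4$. Let $D=\bigcup B_\rho(x_i)$ with $\rho\le\rho_0$. A unit ball that meets $D$ contains at most $3\Theta/4$ of the measure of $E\cup D$. By continuity, some $\rho\in[0,\rho_0]$ gives $|E\cup D|=\omega$. ∎

The next lemma is a version of Bucur's argument for shape subsolutions [6].

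**Lemma 2.2.** Let $K,\Lambda>0$, $|\Omega|=\omega$ and $\ell_q(\Omega)\le K$. There is a nonnegative $u\in H(\Omega)$ with $\|u\|_q=1$ and
$$R(u)+\Lambda|\Omega_u|\le\ell_q(\Omega)+\Lambda\omega\tag{2.5}$$
that has the following property. For each $\rho\in(0,1]$ there is $m=m(N,K,\Lambda,\rho)>0$ such that, for all $x$,
$$|\Omega_u\cap B_\rho(x)|\le m\quad\Longrightarrow\quad|\Omega_u\cap B_{\rho/2}(x)|=0.\tag{2.6}$$

*Proof.* Let $u$ minimize $R(u)+\Lambda|\Omega_u|$ among nonnegative functions in $H(\Omega)$ with $\|u\|_q=1$. Then (2.5) holds. Set
$$V(r)=|\Omega_u\cap B_r(x)|,\qquad e(r)=V(r)+\int_{B_r(x)}|\nabla u|^2,$$
and let $\rho/2\le r<s\le\rho$. If $m$ is small, $u$ vanishes on half of $B_s(x)$, and the Sobolev–Poincaré inequality gives
$$\int_{B_s(x)}u^2\le CV(s)^{2/N}e(s),\qquad\int_{B_s(x)}u\le CV(s)^{1/N}e(s).$$

Let $\zeta$ be a cutoff that vanishes on $B_r(x)$, equals $1$ outside $B_s(x)$, and satisfies $|\nabla\zeta|\le2/(s-r)$. For small $m$,
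$$\|\zeta u\|_q^2\ge1-2\int_{B_s(x)}u^q\ge\frac12 .$$
Minimality gives $R(u)+\Lambda V(r)\le R(\zeta u)$. Multiplying by $\|\zeta u\|_q^2$ and expanding $|\nabla(\zeta u)|^2$, we obtain
$$e(r)\le C\int_{B_s(x)}\big(u|\nabla u||\nabla\zeta|+u^2|\nabla\zeta|^2+u^q\big)\le\frac{C\,V(s)^{1/N}e(s)}{(s-r)^2}.$$
Since $e(\rho)\le C$, this shows that $e(3\rho/4)$ is small when $m$ is small. It also shows that $e(r)\le C(s-r)^{-2}e(s)^{1+1/N}$. De Giorgi's iteration lemma now gives $e(\rho/2)=0$. ∎

**Remark 2.3.** By (2.6) with $\rho=1$, the set $\Omega_u$ is covered, up to a null set, by at most $\omega/m$ balls of radius $2$. Group these balls according to the connected components of the union of the concentric balls of radius $4$. We can translate the groups into a fixed ball $B_{R_0}$, with $R_0=R_0(N,K,\Lambda)$, keeping them at mutual distance at least $4$. This leaves $|\Omega_u|$, $\Theta(\Omega_u)$, $\mathcal A(\Omega_u)$, $\|u\|_q$ and $R(u)$ unchanged.

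## 3. Linearization at the ball. Proof of Theorem 1.6

Let $\varphi$ be the positive minimizer for $\ell_q(B)$ with $\|\varphi\|_{L^q(B)}=1$. Continue it to $\mathbb R^N$ as a radial solution of $-\Delta\varphi=L\varphi^{q-1}$. Fix $r_0>1$ such that $\varphi'<0$ on $(0,r_0]$, and put
$$\kappa=\varphi'(1)^2,\qquad b=(q-1)L,\qquad \beta=\begin{cases}-1&\text{if }q=1,\\ N-1&\text{if }q=2.\end{cases}$$
Pohozaev's identity gives $\kappa\omega=\gamma L$, and the equation gives $\varphi''(1)=-\beta\varphi'(1)$. The linearized energy is
$$\mathcal Q(f)=\int_B\big(|\nabla f|^2-bf^2\big)+\beta\int_{\partial B}f^2 .$$

Expand $f\in H^1(B)$ in spherical harmonics. In degree $k\ge1$, the least energy with a given trace is attained by the radial profile $r^k$ if $q=1$, and by $r^{-\nu}J_{\nu+k}(jr)$ if $q=2$. In degree $0$, a function with zero trace has nonnegative energy. So, if the trace $h$ of $f$ has zero mean,
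$$\mathcal Q(f)\ge N\omega\sum_{k\ge1}\mu_k^{(q)}\|h_k\|_2^2 .\tag{3.1}$$
This variational description also shows that $0=\mu_1^{(q)}<\mu_2^{(q)}<\mu_3^{(q)}<\cdots$.

**Lemma 3.1.** Let $0\le u\in H^1(\mathbb R^N)$ with $\|u\|_q=1$. Suppose that $\Omega=\Omega_u\subset B_{r_0}$ and $|\Omega|=\omega$. Put
$$w=u-\varphi,\qquad\chi=1_\Omega-1_B,\qquad\varepsilon^2=\int_\Omega\big(|\nabla w|^2+w^2\big)+\int_{\Omega\triangle B}\varphi^2 .$$
Then
$$R(u)-L=\int_\Omega\Big(|\nabla w|^2-bw^2+\beta\operatorname{div}(w^2x)\Big)+O\Big(\int_{\Omega\triangle B}\varphi^2\Big).\tag{3.2}$$
Moreover, $v=u-\varphi1_B$ satisfies
$$\int_{\Omega\triangle B}|\varphi|\le C\varepsilon^2,\qquad|\Omega\triangle B|+\|\nabla v\|_1+\|v\|_{2N/(N-1)}\le C\varepsilon.\tag{3.3}$$

*Proof.* Let $W=\kappa-|\nabla\varphi|^2+b\varphi^2$. Expand $|\nabla w|^2-bw^2$ on $\Omega$, and use $\int\nabla u\cdot\nabla\varphi=L\int u\varphi^{q-1}$ together with $\int\chi=0$. For both values of $q$ this gives
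$$R(u)-L=\int_\Omega\big(|\nabla w|^2-bw^2\big)+\int\chi W.$$
The radial function $W-\beta\operatorname{div}(\varphi^2x)$ and its derivative vanish at $r=1$, so it is $O(\varphi^2)$ on $B_{r_0}$. The function $w^2-\varphi^2=u^2-2u\varphi$ is in $W^{1,1}$ and vanishes outside $\Omega$, and $\int_B\operatorname{div}(\varphi^2x)=0$. Therefore
$$\int_\Omega\operatorname{div}(w^2x)=\int\chi\operatorname{div}(\varphi^2x)=2\int_{\Omega\triangle B}r|\varphi\varphi'|+N\int\chi\varphi^2 .\tag{3.4}$$
This proves (3.2).

On $B_{r_0}$ we have $|\varphi|\le C(r|\varphi\varphi'|+\varphi^2)$, so (3.4) gives the first bound in (3.3). Since $|\varphi|\ge c|r-1|$ there, we get $|\Omega\triangle B|\le Ct+C\varepsilon^2/t$ for every $t>0$. Hence $|\Omega\triangle B|\le C\varepsilon$.

Next, almost everywhere,
$$\nabla v=1_\Omega\nabla w+\chi\nabla\varphi,\qquad\nabla|v|=\operatorname{sgn}(v)1_\Omega\nabla w+|\chi|\nabla\varphi.\tag{3.5}$$
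In particular, $\|\nabla v\|_1\le C\varepsilon$. Finally, the function $p=u^2-2u\varphi+\varphi^21_B$ satisfies $p\ge v^2$ and
$$\nabla p=2\cdot1_\Omega\,w\nabla w-2\chi\varphi\nabla\varphi.$$
Thus $\|\nabla p\|_1\le C\varepsilon^2$, and Sobolev's inequality gives the last bound. ∎

*Proof of Theorem 1.6.* We may assume that $|\Omega_n|=\omega$ and that the ratio converges to a finite limit. Write $\delta_n=\delta_q(\Omega_n)$, so that $\delta_n\le C\mathcal A(\Omega_n)^2\to0$.

**Step 1. Reduction.** Apply Lemma 2.2 with $\Lambda=\gamma L/(2\omega)$. It gives functions $u_n$, and we write $|\Omega_{u_n}|=(1-t_n)\omega$. By (2.3) and (2.5),
$$1+\gamma t_n\le(1-t_n)^{-\gamma}\le R(u_n)/L\le1+\delta_n+\gamma t_n/2 .$$
It follows that $t_n\le2\delta_n/\gamma$ and $(1-t_n)^\gamma R(u_n)/L\le1+\delta_n$. By (2.1), $\mathcal A(\Omega_{u_n})=(1+o(1))\mathcal A(\Omega_n)$. By (2.6), $\Omega_{u_n}$ lies in an $o(1)$-neighborhood of a unit ball.

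After a dilation, a translation and a renormalization, we may therefore replace $\Omega_n$ by $\Omega_{u_n}$ and $\delta_n$ by $R(u_n)/L-1$. We then have $\|u_n\|_q=1$ and
$$\Omega_n\subset B_{1+o(1)},\qquad|\Omega_n\triangle B|\to0,\qquad\int\chi_n=0,\qquad\int x\chi_n=0.\tag{3.6}$$
Every weak limit of $u_n$ is a nonnegative minimizer for $\ell_q(B)$. Hence $u_n\to\varphi1_B$ strongly in $H^1$, and $0<\varepsilon_n\to0$.

**Step 2. Compactness.** By (3.3), along a subsequence, $v_n/\varepsilon_n\to f$ strongly in $L^2$, with $f=0$ outside $B$. We claim that
$$\int_{\Omega_n\triangle B}\varphi^2=o(\varepsilon_n^2).\tag{3.7}$$
On $\Omega_n\setminus B$ this follows from (3.3), since $|\varphi|=o(1)$ there. On $B\setminus\Omega_n$ we have $\varphi^2=v_n^2$, and we use (3.3) with Hölder's inequality. As $v_n=1_{\Omega_n}w_n+\chi_n\varphi$, it follows that $1_{\Omega_n}w_n/\varepsilon_n\to f$ in $L^2$.

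By (3.3), the measures $\chi_n/\varepsilon_n$ and $|\chi_n|/\varepsilon_n$ are bounded, and their weak limits are carried by $\partial B$. The other terms on the right in (3.5), divided by $\varepsilon_n$, are bounded in $L^2$. We pass to the limit in (3.5) and separate the absolutely continuous and singular parts. This gives $f\in H^1(B)$ and $1_{\Omega_n}\nabla w_n/\varepsilon_n\rightharpoonup1_B\nabla f$. Denoting by $h$ the trace of $f$, it also gives
$$\frac{\chi_n}{\varepsilon_n}\rightharpoonup\frac h{\sqrt\kappa}\,\mathcal H^{N-1}|_{\partial B},\qquad\frac{|\Omega_n\triangle B|}{\varepsilon_n}\to\frac{N\omega}{\sqrt\kappa}\|h\|_1 .\tag{3.8}$$
By (3.6), $h_0=h_1=0$. From (3.2) and (3.7),
$$\frac{L\delta_n}{\varepsilon_n^2}=\frac1{\varepsilon_n^2}\int_{\Omega_n}|\nabla w_n|^2-b\int_Bf^2+\beta\int_{\partial B}h^2+o(1)\ge\mathcal Q(f)+o(1).\tag{3.9}$$

**Step 3. The trace is not zero.** Suppose that $h=0$. Then (3.8) gives $\delta_n\le C|\Omega_n\triangle B|^2=o(\varepsilon_n^2)$. So $f\in H^1_0(B)$ and $\mathcal Q(f)\le0$.

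If $q=1$, this forces $f=0$. If $q=2$, then $f$ is a multiple of $\varphi$. The normalization gives $2\int_Bv_n\varphi=-\|v_n\|_2^2=O(\varepsilon_n^2)$, so again $f=0$.

By (3.7) and the definition of $\varepsilon_n$, we then have $\varepsilon_n^{-2}\int_{\Omega_n}|\nabla w_n|^2\to1$. Now (3.9) gives $L\delta_n/\varepsilon_n^2\to1$, a contradiction.

**Step 4. Conclusion.** Choose $s$ with values $\pm1$ such that $sh=|h|$. By the Cauchy–Schwarz inequality,
$$\|h\|_1^2=\Big(\sum_{k\ge2}\langle h_k,s_k\rangle\Big)^2\le S(\mu^{(q)})\sum_{k\ge2}\mu^{(q)}_k\|h_k\|_2^2 .\tag{3.10}$$
Since $\mathcal A(\Omega_n)\le|\Omega_n\triangle B|/\omega$, the relations (3.1) and (3.8)–(3.10) give
$$\liminf\frac{\delta_n}{\mathcal A(\Omega_n)^2}\ge\frac{\kappa\omega}{LN\,S(\mu^{(q)})}=\frac{\gamma}{N\,S(\mu^{(q)})}.\qquad∎$$

## 4. Two-valued weights on the sphere

In this section $s:\partial B\to\{-1,1\}$ is measurable and $m_k=\|s_k\|_2^2$, so that $\sum_km_k=1$.

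### 4.1. The mass in degree two

The proof of the next lemma uses a path of steepest descent, a classical device for Gaussian quadratic forms (see [17]).

**Lemma 4.1.** Every spherical harmonic $f$ of degree $2$ satisfies $\|f\|_1^2\le M_N\|f\|_2^2$, where
$$M_N=\frac{N+2}{2\pi}\,\frac{\Gamma(\frac N4+\frac12)^2}{\Gamma(\frac N4+1)^2}\le\frac2\pi\,\frac{N+2}{N+1}.\tag{4.1}$$
Consequently, $m_2\le M_N$.

*Proof.* After a rotation and a normalization, $f=\sum a_ix_i^2$ with $\sum a_i=0$ and $\sum a_i^2=N$. Let $G$ be a standard Gaussian vector and $Z=\frac12\sum a_iG_i^2$. Polar coordinates give
$$\mathbb E|Z|=\frac N2\|f\|_1,\qquad\|f\|_2^2=\frac2{N+2}.$$
The function $\Phi(z)=\prod(1-a_iz)^{-1/2}$, with principal branches, is holomorphic in the upper half-plane and near $0$. It satisfies $\Phi(z)=1+O(z^2)$ at $0$, $\Phi(z)\to0$ at infinity, and $\Phi(iy)=\mathbb Ee^{iyZ}$. Hence
$$\mathbb E|Z|=\frac2\pi\int_0^\infty\frac{1-\operatorname{Re}\Phi(iy)}{y^2}\,dy=\frac2\pi\operatorname{Im}\int_0^{i\infty}\frac{\Phi(z)-1}{z^2}\,dz .$$

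For fixed $y>0$, consider $\theta(x,y)=\sum\arg\big(1-a_i(x+iy)\big)$. It satisfies
$$\partial_x\theta=-\sum_{a_i\ne0}\frac{y}{|x+iy-1/a_i|^2}<0 .$$
As the $a_i$ take both signs, $\theta$ is positive for $x\to-\infty$ and negative for $x\to+\infty$. So $\{\theta=0\}$ is a smooth curve $\mathcal C=\{x(y)+iy:y>0\}$.

For small fixed $x$ we have $\theta(x,y)=-y\sum a_i/(1-a_ix)+O(y^2)$, and the last sum has the sign of $x$. Therefore $x(y)\to0$ as $y\to0$. On $\mathcal C$ the function $\Phi$ is real and positive, and $\Phi'\neq0$ because $\partial_x\theta\ne0$. Thus $\Phi$ decreases from $1$ to $0$ along $\mathcal C$. Let $z(m)$ be the point of $\mathcal C$ where $\Phi=m$.

We move the path of integration to $\mathcal C$ and integrate by parts:
$$\mathbb E|Z|=\frac2\pi\operatorname{Im}\int_{\mathcal C}\frac{d\Phi}z\le\frac2\pi\int_0^1\frac{dm}{|z(m)|}.$$
The arithmetic–geometric mean inequality and $\sum a_i=0$ give
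$$m^{-4}=\prod|1-a_iz(m)|^2\le\big(1+|z(m)|^2\big)^N.$$
Consequently,
$$\mathbb E|Z|\le\frac2\pi\int_0^1\big(m^{-4/N}-1\big)^{-1/2}dm=\frac2{\sqrt\pi}\,\frac{\Gamma(\frac N4+\frac12)}{\Gamma(\frac N4)},$$
which is the claimed inequality.

For the bound in (4.1), let $g(a)=(a+\frac14)\Gamma(a+\frac12)^2/\Gamma(a+1)^2$. Then $g(a+1)>g(a)$ and $g(a)\to1$ as $a\to\infty$, so $g(N/4)<1$.

Finally, $m_2=\langle s,s_2\rangle\le\|s_2\|_1\le\sqrt{M_Nm_2}$. ∎

For an increasing sequence $\mu$, the lemma implies
$$S(\mu)\le\frac{M_N}{\mu_2}+\frac{1-M_N}{\mu_3}.\tag{4.2}$$

### 4.2. The mass forced by the jump

In high dimension we need slightly more than (4.2). We use the subadditivity of rotation sensitivity, an idea of Kindler and O'Donnell [14].

**Lemma 4.2.** If $N\ge12$, then $S(\mu^{(1)})\le0.808+0.308/N$.

*Proof.* Extend functions on $\partial B$ to be homogeneous of degree $0$. Let $G,G'$ be independent standard Gaussian vectors, and put
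$$G^i=\cos(i\pi/10)\,G+\sin(i\pi/10)\,G',\qquad i=0,\dots,5.$$
Since $s$ takes the values $\pm1$,
$$1-s(G^0)s(G^5)\le\sum_{i=0}^4\big(1-s(G^i)s(G^{i+1})\big).$$
The vectors $G^0$ and $G^5$ are independent, and consecutive vectors have correlation $\rho=\cos(\pi/10)$. Let $\mathcal L\ge0$ be the Ornstein–Uhlenbeck operator. It commutes with rotations, so taking expectations gives
$$\sum_{k\ge1}m_k\le5\sum_{k\ge1}\big\langle s_k,(1-\rho^{\mathcal L})s_k\big\rangle .\tag{4.3}$$

Each scalar product on the right is at most $m_k$. It is also at most
$$|\log\rho|\;\mathbb E|\nabla s_k(G)|^2=|\log\rho|\,\frac{k(k+N-2)}{N-2}\,m_k .$$
We have $5|\log\rho|<0.251$. For $N\ge12$, the terms $k=2$ and $k=3$ on the right of (4.3) are therefore at most $0.61\,m_2$ and $m_3$.

With $t=1-m_2-m_3$, inequality (4.3) now gives $0.39\,m_2\le4t$. Hence
$$\sum_{k\ge2}\frac{m_k}{k-1}\le m_2+\frac{m_3}2+\frac t3=\frac12+\frac{m_2}2-\frac t6\le\frac12+0.48375\,m_2 ,$$
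and Lemma 4.1 concludes the proof. ∎

### 4.3. Comparison with unions of balls

Define
$$\psi(t)=\frac89\,\frac{t+1}{t^2\,(3^{1/t}-1)} .$$

**Proposition 4.3.**

1. $S(\mu^{(1)})<\psi(N/2)$ for $N\ge3$, and $S(\mu^{(1)})<1$ for $N=2$.
2. $(N+1)S(\mu^P)<\psi(N)$ for $N\ge2$.
3. $S(\mu^{(2)})<1/2$ for $N=2$.

*Proof.* From $1/(e^x-1)\ge1/x-1/2$ we get
$$\psi(t)\ge0.809+\frac{0.364}t-\frac{0.445}{t^2}.$$
For $N\ge12$, both $\psi(N)$ and $\psi(N/2)$ therefore exceed $0.809+0.32/N$. Since $(N+1)S(\mu^P)\le S(\mu^{(1)})$, Lemma 4.2 proves (1) and (2) in this range.

For $N\le11$, we use (4.1) and (4.2):
$$S(\mu^{(1)})\le U_1:=\frac12+\frac{N+2}{\pi(N+1)},\qquad(N+1)S(\mu^P)\le U_P:=\frac{N+1}{2(N+2)}+\frac{N+3}{\pi(N+1)}.$$
In the table, $U_1$ and $U_P$ are rounded up and $\psi$ is rounded down.

| $N$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|---|---|
| $U_1$ | .925 | .898 | .882 | .872 | .864 | .859 | .854 | .851 | .848 | .845 |
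| $\psi(N/2)$ | – | .914 | .910 | .902 | .893 | .885 | .878 | .873 | .868 | .863 |
| $U_P$ | .906 | .878 | .863 | .853 | .847 | .843 | .840 | .837 | .835 | .833 |
| $\psi(N)$ | .910 | .893 | .878 | .868 | .860 | .854 | .849 | .845 | .842 | .839 |

This proves (1) and (2).

For $N=2$ we have $M_2=8/\pi^2$ and $5.783<j^2<5.784$. The Bessel recurrence gives
$$\mu_2^{(2)}=\frac{j^2}2-1>1.89,\qquad\mu_3^{(2)}=\frac{2j^2}{8-j^2}-2>3.21 .$$
By (4.2), $S(\mu^{(2)})<0.49$. ∎

## 5. Existence of optimal sets. Proof of Theorem 1.1

A union of $n$ equal, distant balls has
$$\mathcal A=2(1-1/n),\qquad\delta_1=\delta_2=n^{2/N}-1,\qquad\delta_P=n^{1/N}-1.\tag{5.1}$$

**Proposition 5.1.** Let $N\ge2$ and $q\in\{1,2\}$. If $c_q<\gamma/(NS(\mu^{(q)}))$, then $c_q$ is attained by an open set, which is bounded if $q=1$.

*Proof.* Write $c=c_q$, and take a minimizing sequence with $|\Omega_n|=\omega$. By Theorem 1.6, along a subsequence, $\mathcal A(\Omega_n)\to a>0$ and $\delta_q(\Omega_n)\to ca^2$. We first find a nonzero $u\ge0$ in $H^1(\mathbb R^N)$ such that
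$$|\Omega_u|\le\omega,\qquad\Theta(\Omega_u)\le\omega(1-a/2),\qquad R(u)\le L(1+ca^2).\tag{5.2}$$

**Step 1. The case $q=2$.** Let $u_n\ge0$ be normalized first eigenfunctions. They are bounded in $H^1$ and their supports have measure at most $\omega$. Hence $|\{u_n>\eta\}|\ge\eta$ for some fixed $\eta>0$. By Lieb's compactness lemma [16], a subsequence of suitable translates converges, weakly and almost everywhere, to some $u\ne0$.

Fatou's lemma gives the first two bounds in (5.2). Passing to the limit in (2.4) gives $-\Delta u\le L(1+ca^2)u$, and testing with $u$ gives the third.

**Step 2. The case $q=1$.** Here several distant pieces may contribute, so we use Lemma 2.2. For $\eta>0$, consider
$$g(t)=(1+ca^2+\eta t)(1-t)^\gamma-1-c\Big(\frac{a-2t}{1-t}\Big)^2 .$$
Then $g(0)=0$ and
$$g'(0)=\eta-\big[\gamma-4ca+(\gamma+2)ca^2\big].$$
By (5.1), $c\le2^{2/N}-1\le2/N=\gamma-1$. Hence $4c<\gamma(\gamma+2)$, and the bracket is positive for every $a$. We can thus fix $\eta>0$ and $t_0\in(0,a/2)$ such that $g<0$ on $(0,t_0]$.

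Apply Lemma 2.2 with $\Lambda=\eta t_0L/\omega$. Write $|\Omega_{u_n}|=(1-s_n)\omega$ and $t_n=\min\{s_n,t_0\}$. By (2.5),
$$R(u_n)/L\le1+\delta_1(\Omega_n)+\eta t_n .$$
Choose $E_n$ with $\Omega_{u_n}\subset E_n\subset\Omega_n$ and $|E_n|=(1-t_n)\omega$. By (2.2) and (2.3), applied to $u_n$ and $E_n$, every limit point $t$ of $t_n$ satisfies $g(t)\ge0$. So $t_n\to0$, and $\limsup R(u_n)\le L(1+ca^2)$.

We also have $\Theta(\Omega_{u_n})\le\Theta(\Omega_n)$. By Remark 2.3, we may assume that the $u_n$ are supported in a fixed ball. A subsequence then converges, weakly in $H^1$ and strongly in $L^1$, to a compactly supported $u$ that satisfies (5.2).

**Step 3. Openness.** Normalize $\|u\|_q=1$, and let $E=\Omega_u\cup D$ be given by Lemma 2.1. Then $\mathcal A(E)\ge a$. By (2.3) and (5.2), $\mathcal A(E)=a$, $R(u)=L(1+ca^2)$, and $u$ minimizes $R$ in $H(E)$. In particular, $u$ is bounded.

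Let $\tilde u$ be the harmonic replacement of $u$ in a small ball $B_r(x)$. Applying (2.3) to $E\cup B_r(x)$ and using (2.1), we get $R(\tilde u)\ge R(u)-Cr^N$. Since $\|\tilde u\|_q^2\ge1-Cr^N$, it follows that
$$\int_{B_r(x)}|\nabla(u-\tilde u)|^2\le Cr^N .$$
The standard Morrey iteration shows that $u$ is Hölder continuous. Thus $E$ is open, $u\in H^1_0(E)$, and $\delta_q(E)\le c\,\mathcal A(E)^2$. If $q=1$, the set $E$ is bounded. ∎

*Proof of Theorem 1.1.* Let $q=1$ and $N\ge3$. By (5.1) with $n=3$ and Proposition 4.3,
$$c_1\le\frac9{16}\big(3^{2/N}-1\big)=\frac{N+2}{N^2\,\psi(N/2)}<\frac\gamma{N\,S(\mu^{(1)})}.$$
If $N=2$, two discs give $c_1,c_2\le1$. The two thresholds are $1/S(\mu^{(1)})$ and $1/(2S(\mu^{(2)}))$, and both exceed $1$ by Proposition 4.3. In each case Proposition 5.1 applies. ∎

## 6. The free boundary at the jump. Proof of Theorem 1.2

Suppose that a strictly convex set $\Omega$, with $|\Omega|=\omega$, minimizes $\delta_q-\tau\mathcal A$. It is not a ball, because $\delta_q=O(\mathcal A^2)$ on nearly round ellipsoids. We may assume that $B$ is a Fraenkel ball of $\Omega$. Then $\partial\Omega\cap B$ and $\partial\Omega\setminus\overline B$ are both nonempty.

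Let $u\ge0$ be the minimizer for $\ell_q(\Omega)$ with $\|u\|_q=1$. By convexity, $u$ is Lipschitz and belongs to $H^2(\Omega)$. We denote outer normals by $n$, and we put $K=\Omega\cap B$.

**Step 1. A two-valued weight.** Call $\sigma:\partial\Omega\to[0,1]$ admissible if $\sigma=1$ on $\partial\Omega\cap B$ and $\sigma=0$ on $\partial\Omega\setminus\overline B$. Slicing by lines parallel to a vector $y$ gives
$$\frac d{dt}\Big|_{t=0^+}|(\Omega+ty)\cap B|=\int_{\partial\Omega\cap B}y\cdot n+\int_{\partial\Omega\cap\partial B}\min\{y\cdot n,0\}=\min_\sigma\int_{\partial\Omega}\sigma\,y\cdot n .$$
Since $B$ is a Fraenkel ball, this is nonpositive for every $y$. So the compact convex set of vectors $\int\sigma n$, with $\sigma$ admissible, contains $0$. By Lyapunov's convexity theorem, there is an admissible $\sigma$ with values in $\{0,1\}$ and $\int\sigma n=0$. We extend it by $0$ to the rest of $\partial K$.

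**Step 2. The Bernoulli condition.** Let $X$ be a smooth vector field with $\int_{\partial\Omega}X\cdot n=0$, and let $\Omega_t=(\mathrm{Id}+tX)(\Omega)$. Then $|\Omega_t|=\omega+O(t^2)$.

Fix $x$, and let $K'$ be the convex hull of $\Omega_t\cap B_1(x)$, with support function $h_{K'}$. At almost every $z\in\partial K$ we bound $h_{K'}(n(z))$ by the support function of $\Omega_t$ if $\sigma(z)=1$, and by that of $B_1(x)$ if $\sigma(z)=0$. By strict convexity of $\Omega$, this gives
$$h_{K'}(n)\le z\cdot n+t\sigma\,X(z)\cdot n+(1-\sigma)\,x\cdot n+o(t),$$
uniformly in $z$ and $x$. Since $\int_{\partial K}(1-\sigma)n=0$, Minkowski's first inequality yields
$$N|K|^{1-1/N}|K'|^{1/N}\le\int_{\partial K}h_{K'}(n)\le N|K|+t\int_{\partial\Omega}\sigma X\cdot n+o(t).$$
The right-hand side does not depend on $x$. Hence
$$\Theta(\Omega_t)\le\Theta(\Omega)+t\int_{\partial\Omega}\sigma X\cdot n+o(t).$$

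Hadamard's formula gives $\ell_q(\Omega_t)\le\ell_q(\Omega)-t\int_{\partial\Omega}|\nabla u|^2X\cdot n+o(t)$. Using minimality for both $X$ and $-X$, we find a constant $Q_1$ such that
$$|\nabla u|^2=Q_1+(Q_2-Q_1)\sigma\quad\text{a.e. on }\partial\Omega,\qquad Q_2=Q_1+\frac{2\tau L}\omega.\tag{6.1}$$
Almost every boundary point of a convex set has an interior tangent ball. Hopf's lemma therefore gives $Q_1>0$.

**Step 3. Blow-up.** The argument resembles the classification of half-space blow-ups in [9], but we compare averages, so that tangential crossings are also covered. Compare also [13].

Let $u_i(x)=u(z_i+r_ix)/r_i$, with $z_i\in\partial\Omega$ and $r_i\to0$. Let $\Sigma_i$ be the rescaled boundary. Up to functions that tend to $0$ uniformly,
$$\Delta u_i=|\nabla u_i|\,\mathcal H^{N-1}|_{\Sigma_i},\qquad\operatorname{div}\big(|\nabla u_i|^2I-2\nabla u_i\otimes\nabla u_i\big)=|\nabla u_i|^2\,n\,\mathcal H^{N-1}|_{\Sigma_i}.\tag{6.2}$$
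A subsequence of $u_i$ converges, locally uniformly and strongly in $H^1_{\rm loc}$, to a Lipschitz function $U$. This function is harmonic in the limit convex set and vanishes outside it. By (6.1) and (6.2), $\sup_{B_r}U\ge cr$ for all $r>0$.

Take first a fixed center $z_i=z$. The limit set is the tangent cone at $z$. A positive harmonic function on a convex cone that vanishes on the boundary is homogeneous, and its degree exceeds $1$ unless the cone is a half-space. So every tangent cone is a half-space, and $\partial\Omega$ is $C^1$. Consequently, for arbitrary centers $z_i$, the limit is $U=\alpha(x\cdot e)_+$ with $\alpha>0$ and $|e|=1$.

For small $r$, the average of $\sigma$ over $\partial\Omega\cap B_r(z)$ is continuous in $z$ and takes the values $0$ and $1$. Since $\partial\Omega$ is connected, we can choose $z_i$ so that this average equals $1/2$ at radius $r_i$. We pass to the limit in the two identities (6.2), and evaluate the limit measures on $B_1$. This gives
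$$\alpha=\frac{\sqrt{Q_1}+\sqrt{Q_2}}2,\qquad\alpha^2=\frac{Q_1+Q_2}2 .$$
Hence $Q_1=Q_2$, which contradicts $\tau>0$.

The assertion on optimal sets follows from Section 1.1. ∎

## 7. The quantitative isoperimetric inequality. Proof of Theorem 1.3

For the perimeter, the role of Theorem 1.6 is played by the selection principle of Cicalese and Leonardi [7], which we recall. Let $c_{\rm loc}$ be the infimum of $\liminf\delta_P(E_n)/\mathcal A(E_n)^2$ over all sequences with $0<\mathcal A(E_n)\to0$. Then $c_{\rm loc}$ is the limit of this ratio along a sequence of sets of measure $\omega$ with boundaries
$$\{(1+h^n(x))x:x\in\partial B\},\qquad\|h^n\|_{C^1}\to0 .$$

**Step 1. The local constant.** Translate these sets so that their barycenter is $0$; the new functions $h=h^n$ still tend to $0$ in $C^1$. The volume and barycenter conditions give $\|h_0\|_2+\|h_1\|_2=O(\|h\|_2^2)$. Fuglede's expansion [10] then gives
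$$\delta_P=\Big(\frac12+o(1)\Big)\sum_{k\ge2}\mu_k^P\|h_k\|_2^2,\qquad\mathcal A\le(N+o(1))\|h\|_1 .$$
Arguing as in (3.10), we obtain $c_{\rm loc}\ge1/(2N^2S(\mu^P))$. By (5.1) and Proposition 4.3,
$$c_P\le\frac9{16}\big(3^{1/N}-1\big)=\frac{N+1}{2N^2\,\psi(N)}<c_{\rm loc}.$$
So there is a minimizing sequence with $|E_n|=\omega$, $\mathcal A(E_n)\to a>0$ and $\delta_P(E_n)\to c_Pa^2$.

**Step 2. Compactness.** Let $F_n$ minimize $P(F)+\Lambda|E_n\setminus F|$ among subsets $F$ of $E_n$, and write $|F_n|=(1-t_n)\omega$. Then
$$P(F_n)+\Lambda\omega t_n\le P(E_n).$$
For large $\Lambda$ this gives $t_n\le1/2$. By (2.1),
$$0\le\delta_P(F_n)-c_P\mathcal A(F_n)^2\le o(1)-\Big(\frac\Lambda N-C\Big)t_n,$$
where $C$ does not depend on $\Lambda$. Fixing $\Lambda$ large, we conclude that $t_n\to0$.

Let $V(r)=|F_n\cap B_r(x)|$. Comparing $F_n$ with $F_n\setminus B_r(x)$ and using the isoperimetric inequality, we get
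$$N\omega^{1/N}V^{1-1/N}\le2V'+\Lambda V\quad\text{for a.e. }r .$$
Hence $V(r)\ge cr^N$ at every point of the essential support of $F_n$, for all $r$ below a fixed radius. So $F_n$ is covered by a bounded number of unit balls. As in Remark 2.3, we move its pieces into a fixed ball without changing its measure, perimeter or asymmetry.

A subsequence now converges in $L^1$ to a bounded set $E$ with $|E|=\omega$ and $\mathcal A(E)=a$. By lower semicontinuity of the perimeter, $\delta_P(E)\le c_Pa^2$. Thus $E$ attains $c_P$. ∎

## References

[1] M. Allen, D. Kriventsov, R. Neumayer. Sharp quantitative Faber–Krahn inequalities and the Alt–Caffarelli–Friedman monotonicity formula. *Ars Inven. Anal.*, 2023.

[2] A. Alvino, V. Ferone, C. Nitsch. A sharp isoperimetric inequality in the plane. *J. Eur. Math. Soc.* 13, 2011.

[3] C. Bianchini, G. Croce, A. Henrot. On the quantitative isoperimetric inequality in the plane. *ESAIM Control Optim. Calc. Var.* 23, 2017.

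[4] L. Brasco, G. De Philippis. Spectral inequalities in quantitative form. In *Shape Optimization and Spectral Theory*, De Gruyter, 2017.

[5] L. Brasco, G. De Philippis, B. Velichkov. Faber–Krahn inequalities in sharp quantitative form. *Duke Math. J.* 164, 2015.

[6] D. Bucur. Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian. *Arch. Ration. Mech. Anal.* 206, 2012.

[7] M. Cicalese, G. P. Leonardi. A selection principle for the sharp quantitative isoperimetric inequality. *Arch. Ration. Mech. Anal.* 206, 2012.

[8] M. Cicalese, G. P. Leonardi. Best constants for the isoperimetric inequality in quantitative form. *J. Eur. Math. Soc.* 15, 2013.

[9] L. Ferreri, B. Velichkov. Regularity for one-phase Bernoulli problems with discontinuous weights and applications. arXiv preprint, 2023.

[10] B. Fuglede. Stability in the isoperimetric problem for convex or nearly spherical domains in $\mathbb R^n$. *Trans. Amer. Math. Soc.* 314, 1989.

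[11] N. Fusco, F. Maggi, A. Pratelli. The sharp quantitative isoperimetric inequality. *Ann. of Math.* 168, 2008.

[12] A. Guerra, J. M. Machado, J. P. G. Ramos. On the effective sharp stability of the Faber–Krahn inequality. arXiv:2609.07772, 2026.

[13] D. Jerison, C. Kenig. The logarithm of the Poisson kernel of a $C^1$ domain has vanishing mean oscillation. *Trans. Amer. Math. Soc.* 273, 1982.

[14] G. Kindler, R. O'Donnell. Gaussian noise sensitivity and Fourier tails. *IEEE Conference on Computational Complexity*, 2012.

[15] T. König. Stability for the Sobolev inequality: existence of a minimizer. arXiv preprint, 2022.

[16] E. H. Lieb. On the lowest eigenvalue of the Laplacian for the intersection of two domains. *Invent. Math.* 74, 1983.

[17] S. O. Rice. Distribution of quadratic forms in normal random variables: evaluation by numerical integration. *SIAM J. Sci. Statist. Comput.* 1, 1980.
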